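\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\db}{\bar\partial}
\newcommand{\Db}{\bar D}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}

\title[Hedgehogs in neighborhoods of elliptic curves]{Two dimensional neighborhoods of elliptic curves: hedgehogs and materialization of resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 32, 37F50}
\thanks{Key words: elliptic curves, Ueda theory, laminations, small divisors}

\begin{document}

\begin{abstract}
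Let $C$ be an elliptic curve with zero self-intersection in a complex surface. All formal foliations having $C$ as a leaf may diverge. We prove that every thin tube around $C$ nevertheless contains a hedgehog: a compact lamination by entire curves, with connected transversal, which contains $C$ and reaches the boundary. No assumption is made on the normal bundle. When this bundle is not torsion, the hedgehog is tangent to infinite order to the unitary formal foliation, and it is a neighborhood of $C$ exactly when the embedding is vertically linearizable. Under a double logarithmic arithmetic condition, we also prove that vertical linearization fails if and only if other elliptic curves accumulate on $C$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C=\C/\Gamma$ be an elliptic curve, embedded in a smooth complex surface $U$ with $C\cdot C=0$. Since Arnold's work \cite{Arnold}, the germ $(U,C)$ has been compared with a germ of diffeomorphism of $(\C,0)$ at an indifferent fixed point, the normal bundle $N_C$ playing the role of the multiplier. Its formal structure is now completely known. Our purpose is to find what remains of that structure in $U$ when the normalizing series diverge, and what makes them diverge.

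\subsection{Some known results}

{\bf Formal foliations.}
If $N_C$ is not torsion, then $(U,C)$ is formally linearizable \cite{Arnold}. The torsion case was classified by Loray, Thom and Touzet \cite{LTT}. In all cases $C$ is a leaf of a formal foliation. In the non torsion case, exactly one of these foliations has unitary linear holonomy \cite[\S3.1]{LTT}, and we denote it by $\F_0$.

The neighborhood is {\bf vertically linearizable} if $C$ has a multivalued holomorphic reduced equation $t=0$ whose determinations differ by constant factors of modulus one. This is Ueda's class $(\beta)$ \cite{Ueda}. For non torsion $N_C$, it means that the first integral of $\F_0$ with linear monodromy converges. This holds under a diophantine condition on $N_C$ \cite{Arnold,Ueda}, and under a Brjuno condition \cite{Ogawa}. Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} have recently removed all arithmetic conditions when $C$ is anticanonical or $U$ is compact.

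{\bf Divergence.}
A general neighborhood may carry no holomorphic foliation having $C$ as a leaf. The existence of one had been conjectured in the comments to Arnold's Problem 1989--11, and was disproved by Mishustin \cite{Mishustin}. For torsion $N_C$, the divergence is explained by the Stokes phenomenon of Loray, Touzet and Voronin \cite{LTV}. For non torsion $N_C$, Arnold attributed it to the elliptic curves which bifurcate from $C$ when $N_C$ crosses a torsion point. This {\bf materialization of resonances} produces non linearizable examples \cite{Arnold,ArnoldBook,IP}. Other families of examples are built in \cite[\S6.3]{LTT}, where it is stressed how little is known beyond the diophantine case.

{\bf One dimensional dynamics.}
For a germ $f(z)=e^{2i\pi\alpha}z+\cdots$, the corresponding questions were answered by two theorems of P\'erez-Marco. First, every small disc contains an invariant continuum joining $0$ to the boundary, called a Siegel compactum or a {\bf hedgehog} \cite{PM97}. Second, let $\alpha$ be irrational, with convergents $p_n/q_n$. All non linearizable germs with rotation number $\alpha$ have periodic orbits tending to $0$ if and only if $\sum q_n^{-1}\log\log q_{n+1}<\infty$ \cite{PM93}. When $C$ is a leaf of a holomorphic foliation, one can apply this theory to the holonomy, as Koike and Ogawa do in \cite{KO}. Without a foliation there is no map to iterate. We show that both theorems nevertheless have counterparts for arbitrary neighborhoods.

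\subsection{Existence of hedgehogs}

A {\bf tube} is a closed neighborhood $T$ of $C$ with $C^\infty$ coordinates $(x,y)\in C\times\{|y|\le1\}$ in which the discs $\{x=\text{const}\}$ are holomorphic, normalized as in Lemma \ref{lem:tube}. Every neighborhood of $C$ contains a tube. A {\bf leaf} is a holomorphic curve given as the graph $y=y(x)$ of a function on the universal cover $\C$ of $C$. Leaves are entire curves.

We call {\bf hedgehog} of $T$ a compact set $H\subset T$ with the following properties:
\begin{itemize}
\item $H$ is the union of a closed family of leaves whose lifts to the universal cover of $T$ are pairwise disjoint; thus $H$ is a lamination;
\item for every $0<r\le1$ there is a closed sublamination $H_r\subset H\cap\{|y|\le r\}$ which contains $C$, meets $\{|y|=r\}$, and has connected intersection with each disc $\{x=\text{const}\}$.
\end{itemize}
Our main result is the following (see the end of section \ref{S:branches}).

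\begin{THM}\label{THM:hedgehog}
Let $C$ be an elliptic curve with $C\cdot C=0$ in a complex surface. Every tube around $C$ contains a hedgehog.
\end{THM}

In particular, every punctured neighborhood of $C$ contains uncountably many pairwise disjoint entire curves. A curve with $C\cdot C<0$ can be contracted \cite{Grauert}, and an elliptic curve with $C\cdot C>0$ moves, because $H^0(C,N_C)\neq0=H^1(C,N_C)$. We deduce:

\begin{cor}
An elliptic curve $C$ in a complex surface has a neighborhood all of whose entire curves lie in $C$ if and only if $C\cdot C<0$.
\end{cor}

\subsection{Hedgehogs and the formal foliation}

Assume that $N_C$ is not torsion. On the universal cover of a tube, $\F_0$ has a formal first integral $\sum_{k\ge1}b_k(x)y^k$ with unitary monodromy. Let $w_M$ be its truncation to degree $M$. The next result, proved in section \ref{S:formal}, says that the hedgehog realizes $\F_0$ geometrically, even when $\F_0$ diverges.

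\begin{THM}\label{THM:formal}
Assume that $N_C$ is not torsion, and let $H$ be any hedgehog.
\begin{enumerate}
\item $H$ is tangent to $\F_0$ to infinite order along $C$. Precisely, for all $M$ and $R$ there is a constant $c$ such that every leaf $y$ of $H$ satisfies
$$|w_M(x,y(x))-w_M(x_0,y(x_0))|\le c\,|y(x_0)|^{M+1}\quad\text{whenever }|x-x_0|\le R.$$
\item $H$ is a neighborhood of $C$ if and only if $(U,C)$ is vertically linearizable.
\end{enumerate}
\end{THM}

So the formal holonomy of $\F_0$ is always the asymptotic expansion at $0$ of an action of $\pi_1(C)$ by homeomorphisms of a plane continuum.

\subsection{Materialization of resonances}

Let $d$ be a flat distance on $\mathrm{Pic}^0(C)$, and set $\omega(K)=\min_{1\le k\le K}d(N_C^{\otimes k},\OO_C)$. For non torsion $N_C$, consider the condition
\begin{equation}\tag{$\mathcal P$}\label{eq:P}
\sum_{j\ge0}2^{-j}\log\log\Big(e+\frac1{\omega(2^j)}\Big)<\infty.
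\end{equation}
Brjuno's condition is the same with a single logarithm. Condition \eqref{eq:P} is far weaker: it allows $\omega(K)$ to be as small as $\exp(-\exp\sqrt K)$. In section \ref{S:material} we prove that, under \eqref{eq:P}, Arnold's mechanism is the only obstruction.

\begin{THM}\label{THM:material}
Assume that $N_C$ is not torsion and satisfies \eqref{eq:P}. Then exactly one of the following holds:
\begin{itemize}
\item $(U,C)$ is vertically linearizable;
\item every neighborhood of $C$ contains a compact elliptic curve disjoint from $C$.
\end{itemize}
On the other hand, every non torsion bundle with unitary monodromy $(1,e^{2i\pi\alpha})$ which violates \eqref{eq:P} is the normal bundle of a neighborhood for which neither holds.
\end{THM}

\subsection{About the proofs}

Leaves are bounded solutions of a nonlinear Cauchy--Riemann equation, which we put in a family where $N_C$ varies. From each torsion value starts a complex curve of periodic leaves. The main point (Proposition \ref{prop:linking}) is that two of these curves cannot both stay inside the tube over a common disc of parameters, however small: otherwise a linking number would take two different values. A Baire argument then yields a lamination. For Theorem \ref{THM:material}, the absence of compact curves makes a holomorphic function on such a curve omit a value. Its logarithm is then controlled, and this replaces each small divisor by its logarithm.

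Several ingredients come from elsewhere. Obtaining hedgehogs as Hausdorff limits from a dense set of parameters is P\'erez-Marco's scheme \cite{PM97}. Laminations arising from non crossing periodic solutions, and the description of holomorphic curves as graphs, follow Moser \cite{Moser86,Moser95}. Following a bifurcating branch by means of a topological invariant goes back to Rabinowitz \cite{Rabinowitz}, and our branches are analogues of the parabolic explosion of \cite{BC}. Tubes made of holomorphic discs, and the equality of the norms of $\partial$ and $\db$ on flat bundles, are also used in \cite{CFSTZ}.

\subsection{Concluding remarks}

Theorems \ref{THM:formal} and \ref{THM:material} concern vertical linearization, which is strictly weaker than full linearization. By \cite{CFSTZ}, the non linearizable rational surfaces of Filip and Tosatti \cite{FT} illustrate the difference. We leave two questions open: whether the hedgehog of a tube is essentially unique when $N_C$ is not torsion, and whether \eqref{eq:P} is sharp for bundles other than those in the last sentence of Theorem \ref{THM:material}.

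\section{Tubes and leaves}\label{S:tubes}

We write $\partial=\partial/\partial x$ and $\db=\partial/\partial\bar x$, and $\Delta(x,\rho)$ for the open disc with center $x$ and radius $\rho$. For $\kappa\in\C$, let
$$e_\kappa(x)=\exp(\kappa\bar x-\bar\kappa x),\qquad\text{so that}\quad|e_\kappa|=1,\quad\db e_\kappa=\kappa e_\kappa,\quad\partial e_\kappa=-\bar\kappa e_\kappa.$$
The $\kappa$ for which $e_\kappa$ is $\Gamma$-periodic form a lattice $\Gamma^*$. The characters of $\C/n\Gamma$ are the $e_\kappa$ with $\kappa\in\frac1n\Gamma^*$. After rescaling $x$, we assume that the non zero elements of $\Gamma^*$ have modulus at least $2$.

\subsection{The equation of leaves}

\begin{lemma}\label{lem:tube}
There are arbitrarily small closed neighborhoods of $C$ with $C^\infty$ coordinates $(x,y)\in C\times\{|y|\le2\}$, where $C=\{y=0\}$ and $x|_C$ is the identity, in which $T^{0,1}U$ is spanned by $\partial_{\bar y}$ and
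$$V=\db+\mu(x,y)\,\partial+\big(\lambda_0y+F(x,y)\big)\partial_y.$$
Here $\lambda_0\in\C$, the functions $\mu=O(y)$ and $F=O(y^2)$ are smooth, and holomorphic in $y$, and $|\mu|\le\frac12$.
\end{lemma}

By definition, a tube is the subset $\{|y|\le1\}$ for such coordinates.

\begin{proof}
Cover $C$ by holomorphic charts $(x_i,y_i)$ with $C=\{y_i=0\}$ and $dx_i|_{TC}=dx$. Let $(\chi_i)$ be a subordinate partition of unity on $C$. As $\deg N_C=0$, the conormal bundle has a smooth nowhere vanishing section, which we write locally as $c_i\,dy_i$. For $p\in C$, the map
$$\Xi_p=\sum_i\chi_i(p)\,\big(x_i-x_i(p),\ c_i(p)y_i\big)$$
is a holomorphic chart centered at $p$, and depends smoothly on $p$. The map $(p,y)\mapsto\Xi_p^{-1}(0,y)$ gives smooth coordinates near $C$ in which all holomorphic functions are holomorphic in $y$.

The matrix $\partial(x_i,y_i)/\partial(x,y)$ is invertible near $C$. Hence there are unique $\mu$ and $G$ such that $\db+\mu\partial+G\partial_y$ kills $x_i$ and $y_i$. They are independent of $i$, holomorphic in $y$, and zero on $C$. Write $G=a(x)y+O(y^2)$ and $a=\lambda_0+\db u$, with $\lambda_0$ constant and $u$ smooth on $C$. Now replace $y$ by a large constant multiple of $e^{-u}y$.
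\end{proof}

The normal bundle is given by the operator $\db-\lambda_0$. Thus $d(N_C^{\otimes k},\OO_C)=\dist(k\lambda_0,\Gamma^*)$ for a suitable normalization of $d$. A graph $y=y(x)$ is holomorphic if and only if it is tangent at each point to a vector $V+c\,\partial_{\bar y}$. This is the case $\lambda=\lambda_0$ of the equation
\begin{equation}\tag{$E_\lambda$}\label{eq:E}
\db y+\mu(x,y)\,\partial y=\lambda y+F(x,y).
\end{equation}
We keep $\mu$ and $F$ fixed and let $\lambda\in\C$ vary.

A {\bf leaf} of \eqref{eq:E} is a $C^1$ solution $y:\C\to\Delta(0,2)$. The group $\Gamma$ acts on leaves by $y\mapsto y(\cdot+\gamma)$. A leaf is {\bf periodic} if it is fixed by $n\Gamma$ for some $n\ge1$. Two leaves are {\bf disjoint} if their difference vanishes nowhere. The complex structure of a leaf is given by $\db+\mu(x,y(x))\partial$. It is quasiconformal to the standard one, so every leaf is biholomorphic to $\C$. Spaces of leaves carry the topology of locally uniform convergence.

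\subsection{Compactness and intersections}

We refer to \cite{AIM} for the classical facts on Beltrami equations used here.

\begin{lemma}\label{lem:est}
\begin{enumerate}
\item There are $p>2$ and $c>0$ such that every $C^1$ function $u$ on $\Delta(0,1)$ with $|\db u|\le\frac12|\partial u|+b$, where $b$ is a constant, satisfies
$$\|u\|_{W^{1,p}(\Delta(0,1/2))}\le c\,(\sup|u|+b).$$
The same bound holds in the H\"older norm of exponent $\epsilon=1-2/p$.
\item For $\lambda$ in a bounded set, the leaves of \eqref{eq:E} are smooth, and their derivatives of each order are uniformly bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
The Beurling transform is an isometry of $L^2$, so its norm on $L^p$ is at most $3/2$ for some $p>2$. Apply $\|\partial v\|_p\le\frac32\|\db v\|_p$ to $v=\chi u$, with $\chi$ a cut-off function. This gives (1). By (1), the coefficient $\mu(x,y(x))$ and the right-hand side of \eqref{eq:E} are uniformly H\"older along leaves. Schauder estimates then give (2).
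\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $y,y'$ be leaves of the same equation \eqref{eq:E}. They are equal or disjoint in each of the following cases:
\begin{enumerate}
\item both are periodic;
\item $y-y'$ is a locally uniform limit of continuous functions, each of which vanishes identically or nowhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference satisfies
\begin{equation}\label{eq:diff}
\big(\db+\mu(x,y')\partial\big)(y-y')=a\,(y-y'),
\end{equation}
where
$$a=\lambda+\frac{F(x,y)-F(x,y')}{y-y'}-\frac{\mu(x,y)-\mu(x,y')}{y-y'}\,\partial y$$
is smooth. So $y-y'$ is locally the product of a nowhere vanishing function and a function holomorphic on the leaf $y'$. If $y\ne y'$, its zeros are therefore isolated and have positive index. On a torus the indices add up to $0$, which gives (1). A zero of positive index persists under uniformly small perturbations, which gives (2).
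\end{proof}

In particular, a non zero periodic leaf of $(E_{\lambda_0})$ is disjoint from $0$, and equal to or disjoint from each of its translates. Its image in $U$ is a smooth compact elliptic curve disjoint from $C$.

\subsection{Hedgehogs as sets of functions}

Let $\HH$ be a compact $\Gamma$-invariant set of continuous functions $y:\C\to\{|y|\le1\}$. We call $\HH$ {\bf radial} if, for every $0<r\le1$, it has a compact connected subset which consists of functions bounded by $r$, contains $0$, and contains a function whose modulus takes the value $r$. A {\bf hedgehog of} \eqref{eq:E} is a radial set of pairwise disjoint leaves of \eqref{eq:E}.

For a hedgehog, each evaluation map $y\mapsto y(x)$ is a homeomorphism onto a compact subset of the plane. So for $\lambda=\lambda_0$ this is the definition of the introduction. The set $H$ is the union of the graphs, and $H_r$ corresponds to the connected component $\HH_r$ of $0$ in $\{y\in\HH:|y|\le r\}$.

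\begin{lemma}\label{lem:limit}
Let $\HH_j$ be radial sets. Assume that each element of $\HH_j$ is a leaf of some \eqref{eq:E} with $|\lambda-\lambda_*|\le\varepsilon_j$, where $\varepsilon_j\to0$. Then a subsequence converges in the Hausdorff sense to a radial set of leaves of $(E_{\lambda_*})$. If each $\HH_j$ is a hedgehog, so is the limit.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:est}, all the $\HH_j$ lie in a compact metrizable space. So a subsequence converges, and its limit is a $\Gamma$-invariant set of leaves of $(E_{\lambda_*})$. Fix $r$. After translating the connected subset of $\HH_j$ given by the definition, we may assume that the value $r$ is taken over a fixed compact fundamental domain. Any Hausdorff limit of these subsets then has the required properties. The last assertion follows from Lemma \ref{lem:disjoint}(2).
\end{proof}

\section{Branches of elliptic curves}\label{S:branches}

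\subsection{Branches and rotation vectors}

Fix $n\ge1$ and an open disc $\Omega\subset\C$. Let $X=C^{1,1/2}(\C/n\Gamma)$, and let
$$Z=\{(y,\lambda)\in X\times\Omega:\ y\text{ is a leaf of }(E_\lambda)\}.$$
This is the zero set of the map $(y,\lambda)\mapsto\db y+\mu(x,y)\partial y-\lambda y-F(x,y)$, which is defined on $\{\sup|y|<2\}\times\Omega$ and takes values in $C^{0,1/2}(\C/n\Gamma)$. The map is holomorphic, and its derivative in $y$ is elliptic, hence Fredholm. By Lyapunov--Schmidt reduction, $Z$ is locally an analytic set of finite dimension.

Let $\kappa\in\Omega\cap\frac1n\Gamma^*$. At $(0,\kappa)$ the derivative in $y$ is $\db-\kappa$, whose kernel and cokernel are spanned by $e_\kappa$. As in \cite{CR}, the reduction gives $y=te_\kappa+O(t^2)$ and the single equation
$$t\,\big(\kappa-\lambda+O(t)\big)=0.$$
Thus, near $(0,\kappa)$, the set $Z$ is the union of the line $\{y=0\}$ and of a smooth curve parametrized by $t$.

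The irreducible component of $Z$ containing the latter has dimension one. We call its normalization $B$ the {\bf branch} of $\kappa$ over $\Omega$ (of period $n$). It is a connected Riemann surface, with a holomorphic map $\sigma\mapsto(y_\sigma,\lambda(\sigma))\in Z$ and a point $o$ mapped to $(0,\kappa)$. The map $\sigma\mapsto y_\sigma$ is not constant. We call $B$ {\bf large} if $\sup|y_\sigma|\ge1$ for some $\sigma\in B$.

A nowhere vanishing function $u\in X$ has a {\bf rotation vector} $\rot(u)\in\frac1n\Gamma^*$. It is the unique $\kappa$ such that $u/e_\kappa$ has a periodic logarithm, and it is locally constant in $u$. Since a discrete set does not disconnect a surface, we have:

\begin{lemma}\label{lem:rot}
Let $\Sigma$ be a connected Riemann surface, and let $\sigma\mapsto u_\sigma\in X$ be holomorphic and not identically zero. Assume that each $u_\sigma$ vanishes identically or nowhere. Then $\rot(u_\sigma)$ is the same for all $\sigma$ such that $u_\sigma\neq0$. \qed
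\end{lemma}

\begin{lemma}\label{lem:branch}
On the branch of $\kappa$, we have $\rot(y_\sigma)=\kappa$ if $y_\sigma\ne0$, and $\lambda(\sigma)=\kappa$ if $y_\sigma=0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:disjoint} and \ref{lem:rot}, $\rot(y_\sigma)$ is a constant. Suppose $y_{\sigma_0}=0$. In a local coordinate, write $y_\sigma=(\sigma-\sigma_0)^k(v+o(1))$ with $v\neq0$. Dividing the equation by $(\sigma-\sigma_0)^k$ gives $\db v=\lambda(\sigma_0)v$. Then $v/e_{\lambda(\sigma_0)}$ is bounded and holomorphic, so $v$ is a multiple of $e_{\lambda(\sigma_0)}$. Hence the constant is $\lambda(\sigma_0)$. Taking $\sigma_0=o$ shows that it is $\kappa$.
\end{proof}

\subsection{The linking argument}

\begin{prop}\label{prop:linking}
\begin{enumerate}
\item If a branch $B$ over $\Omega$ is not large, then $\lambda:B\to\Omega$ is proper and non constant.
\item Among the branches over $\Omega$ of two distinct points $\kappa_1,\kappa_2\in\Omega\cap\frac1n\Gamma^*$, at least one is large.
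\end{enumerate}
In particular, there is a large branch over every disc.
\end{prop}

\begin{proof}
By Lemma \ref{lem:est}, the projection $Z\cap\{\sup|y|\le1\}\to\Omega$ is proper. Irreducible components are closed and normalization is a finite map. So $\lambda:B\to\Omega$ is proper when $B$ is not large. If it were constant, $B$ would be compact, and $\sigma\mapsto y_\sigma$ would be constant. This proves (1).

Suppose that neither of the two branches $B_1,B_2$ is large. By (1), both are finite ramified coverings of $\Omega$. Let $\Sigma$ be the normalization of an irreducible component of $B_1\times_\Omega B_2$. Its projections to $B_1$ and $B_2$ are proper and non constant, hence surjective. Each $\sigma\in\Sigma$ gives two periodic leaves $y^1_\sigma,y^2_\sigma$ of the same equation. They are equal or disjoint by Lemma \ref{lem:disjoint}, and they are not always equal since $\kappa_1\neq\kappa_2$. By Lemma \ref{lem:rot},
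$$\ell=\rot(y^1_\sigma-y^2_\sigma)$$
is independent of $\sigma$ wherever it is defined.

Choose $\sigma$ above the point $o$ of $B_1$. Then $y^1_\sigma=0$ and $\lambda(\sigma)=\kappa_1\ne\kappa_2$. Lemma \ref{lem:branch} shows that $y^2_\sigma\neq0$ and $\ell=\rot(y^2_\sigma)=\kappa_2$. Exchanging the two branches gives $\ell=\kappa_1$, a contradiction.

Finally, every disc contains two points of $\frac1n\Gamma^*$ when $n$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{THM:hedgehog}}

A large branch produces a radial set. Indeed, take a path in it from $o$, stopped at the first point where $\sup|y_\sigma|=1$. Let $P$ be the set of all $\Gamma$-translates of the leaves $y_\sigma$ along this path. It is a finite union of paths, hence compact. Stopping instead at the first point where $\sup|y_\sigma|=r$ shows that $P$ is radial. However, the elements of $P$ solve different equations and may cross. We remove the crossings by choosing the limit parameter carefully.

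By Lemma \ref{lem:limit}, the set of those $\lambda$ for which \eqref{eq:E} has a hedgehog is closed. It is enough to prove that it is dense. Suppose that it misses a disc $\Omega$, and consider all branches, of all periods, over all discs contained in $\Omega$.

The function $\lambda$ is non constant on each of them. Otherwise the branch would be large, by Proposition \ref{prop:linking}(1). Its set $P$ would consist of periodic leaves of a single equation, and would be a hedgehog by Lemma \ref{lem:disjoint}(1).

Let $(O_i)$ be a countable basis of open sets of $C^0(\C)$. Let $A_i\subset\Omega$ be the set of values $\lambda(\sigma)$, where $\sigma$ is a point of one of these branches and $y_\sigma\in O_i$. By the open mapping theorem, $A_i$ is open, so $\partial A_i$ is nowhere dense. By Baire's theorem, used as in \cite{Fort}, we can choose
$$\lambda_*\in\Omega\setminus\bigcup_i\partial A_i.$$
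Take discs $\Omega_j\subset\Omega$ shrinking to $\lambda_*$, a large branch over each $\Omega_j$, and the corresponding radial sets $P_j$. By Lemma \ref{lem:limit}, we may assume that $P_j$ converges to a radial set $\HH$ of leaves of $(E_{\lambda_*})$.

Let $y\in\HH$, and let $O_i$ contain $y$. Then $P_j$ meets $O_i$ for large $j$. Branches are invariant under $\Gamma$, since $\Gamma$ acts on $Z$ preserving each of the two local components at $(0,\kappa)$. So $A_i$ meets $\Omega_j$. Hence $\lambda_*\in\overline{A_i}$, and therefore $\lambda_*\in A_i$. This means that $O_i$ contains a periodic leaf of $(E_{\lambda_*})$.

Thus every element of $\HH$ is a limit of periodic leaves of the single equation $(E_{\lambda_*})$. By the two parts of Lemma \ref{lem:disjoint}, the elements of $\HH$ are pairwise disjoint. So $\HH$ is a hedgehog, contradicting $\lambda_*\in\Omega$. \qed

\section{Hedgehogs and the formal foliation}\label{S:formal}

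From now on $\lambda=\lambda_0$ and $N_C$ is not torsion. Then $e_\lambda(\Gamma)$ is dense in the unit circle. In this section, $\HH$ is a hedgehog of \eqref{eq:E}.

The formal first integral $\sum b_k(x)y^k$ is killed by $V$, and is multiplied by a constant of modulus one under each $\gamma\in\Gamma$. So $b_1e_\lambda$ is bounded and holomorphic, and we normalize $b_1=1/e_\lambda$. We have $Vw_M=O(y^{M+1})$. Consequently, along any leaf, the function $u(x)=w_M(x,y(x))$ satisfies
\begin{equation}\label{eq:u}
u=\frac y{e_\lambda}\big(1+O(y)\big),\qquad\db u+\mu(x,y)\,\partial u=O(y^{M+1}),
\end{equation}
with uniform constants.

\subsection{Leaves move slowly near $C$}

Fix $m\ge1$ and $\eta>0$ with $e^{2m\eta}\le2$. For a non zero leaf $y\in\HH$, write $y=e_\lambda e^\ell$ and set
$$\rho(x)=\sup\{\rho:\ |\ell-\ell(x)|\le\eta\ \text{ on }\Delta(x,\rho)\}\in(0,\infty].$$

\begin{lemma}\label{lem:doubling}
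There is $\delta_0>0$, independent of the leaf, with the following property. If $|y(x)|\le\delta_0$ and $\rho(x)\le|y(x)|^{-m}$, then there is $x'$ with $|x'-x|\le\rho(x)$ and $\rho(x')\le\rho(x)/2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(y_j,x_j)$ with $\delta_j=|y_j(x_j)|\to0$ and radii $\rho_j\le\delta_j^{-m}$. We then have $|\ell_j-\ell_j(x_j)|\le2\eta$ on $\Delta(x_j,\frac32\rho_j)$. Define $u_j$ as in \eqref{eq:u} with $M=m+1$, and set $v_j(\zeta)=u_j(x_j+\rho_j\zeta)/\delta_j$. These functions are uniformly bounded on $\Delta(0,\frac32)$, and
\begin{equation}\label{eq:almost}
|\partial_{\bar\zeta}v_j|\le O(\delta_j)\,|\partial_\zeta v_j|+O(\delta_j).
\end{equation}
By Lemma \ref{lem:est}(1), a subsequence converges locally uniformly to a holomorphic function $v$ with $|v(0)|=1$. Since $|\ell_j-\ell_j(x_j)|$ takes the value $\eta$ on the closure of $\Delta(x_j,\rho_j)$, the function $v$ is not constant.

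As $\HH$ is radial and $\Gamma$-invariant, it contains a leaf $y_j'$ with $|y_j'|\le\delta_j$, with equality at a point within bounded distance of $x_j$. Let $u'_j$ be the corresponding function, and let $s_j=\max(1,\rho_j)$. The functions $u_j'(x_j+s_j\zeta)/\delta_j$ are uniformly bounded and satisfy \eqref{eq:almost} on all of $\C$. By Liouville's theorem, a subsequence converges to a constant $c$, and $|c|=1$. Hence, for each $\gamma\in\Gamma$, and with $x=x_j+\rho_j\zeta$,
$$\frac{y_j(x)-y_j'(x+\gamma)}{\delta_j\,e_\lambda(x)}\longrightarrow v(\zeta)-c\,e_\lambda(\gamma)\quad\text{uniformly for }|\zeta|\le1.$$
The open set $v(\Delta(0,1))$ meets the unit circle, so it contains $c\,e_\lambda(\gamma)$ for some $\gamma$. For large $j$, the leaves $y_j$ and $y'_j(\cdot+\gamma)$ of $\HH$ are then distinct and not disjoint, a contradiction.
\end{proof}

\begin{lemma}\label{lem:slow}
There is $\delta_1>0$, independent of the leaf, such that $|y(x)|\le\delta_1$ implies $\rho(x)>|y(x)|^{-m}$.
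\end{lemma}

\begin{proof}
Suppose that $\delta=|y(x_0)|\le\min(1,\delta_0)$ and $\rho(x_0)\le\delta^{-m}$. Repeated use of Lemma \ref{lem:doubling} gives points $x_k$ with
$$|x_{k+1}-x_k|\le\rho(x_k)\le2^{-k}\delta^{-m},\qquad|y(x_k)|\le e^{k\eta}\delta.$$
These inequalities imply $\rho(x_k)|y(x_k)|^m\le1$, so the construction continues as long as $|y(x_k)|\le\delta_0$. It must stop. Otherwise $x_k$ would converge with $\rho(x_k)\to0$, contradicting the continuity of $\ell$.

So $|y(x_k)|>\delta_0$ for some $k$. Leaves are uniformly Lipschitz, whence $\rho(x_k)\ge c$ for a uniform constant $c>0$. Therefore
$$c\,\delta_0^{2m}\le\rho(x_k)|y(x_k)|^{2m}\le\delta^m,$$
which bounds $\delta$ from below.
\end{proof}

\subsection{Holonomy}

Let $H(x)=\{y(x):y\in\HH\}$. The holonomy $h_x:H(0)\to H(x)$ is the homeomorphism $y(0)\mapsto y(x)$.

\begin{lemma}\label{lem:conformal}
Each $h_x$ is holomorphic in the interior of $H(0)$.
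\end{lemma}

\begin{proof}
The map $h_x$ preserves orientation there, because it depends continuously on $x$ and $h_0$ is the identity. An orientation preserving homeomorphism whose circular dilatation is everywhere $1$ is conformal \cite[Chapter IV]{LV}. So let $y,y_j,y_j'\in\HH$ satisfy $y_j\ne y'_j$ and
$$0<|y_j(0)-y(0)|=|y_j'(0)-y(0)|\to0,$$
and set $Q_j=(y'_j-y)/(y_j-y)$. It is enough to show that $|Q_j(x)|\to1$.

Both $y_j$ and $y_j'$ converge to $y$ in $C^1_{\rm loc}$. The coefficients $a$ in \eqref{eq:diff} for $y_j-y$ and $y_j'-y$ thus have the same limit. In a uniformizing coordinate $\zeta\in\C$ of the leaf $y$, it follows that $\partial_{\bar\zeta}\log Q_j\to0$ locally uniformly. Using Cauchy transforms on discs whose radii tend slowly to infinity, we write $Q_j=e^{s_j}g_j$ on these discs, with $g_j$ holomorphic and $s_j\to0$ uniformly.

The functions $Q_j$ omit $0$, $1$ and $\infty$. Any non constant meromorphic function on $\C$ which is a limit of the $g_j$, or of rescalings of them, is also a limit of the corresponding $Q_j$. It would omit the same three values, which Picard's theorem forbids. By Zalcman's lemma \cite{Zalcman}, the family $(g_j)$ is normal, and all its limits are constant. Since $|Q_j(0)|=1$, we get $|Q_j(x)|\to1$.
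\end{proof}

\subsection{Proof of Theorem \ref{THM:formal}}

(1) We may assume that $\delta=|y(x_0)|$ is small and non zero. Choose $m$ with $m\epsilon\ge M$, where $\epsilon$ is the exponent of Lemma \ref{lem:est}, and let $u=w_{m+1}(x,y(x))$. By Lemma \ref{lem:slow}, $|y|\le e^\eta\delta$ on $\Delta(x_0,\delta^{-m})$. By \eqref{eq:u}, Lemma \ref{lem:est}(1) applies to $u(x_0+\delta^{-m}\zeta)/\delta$ with uniform bounds. For $|x-x_0|\le R$ it gives
$$|u(x)-u(x_0)|\le c\,\delta\,(R\delta^m)^\epsilon=O(\delta^{M+1}).$$
We conclude because $w_{m+1}-w_M=O(y^{M+1})$.

(2) Assume that $H$ is a neighborhood of $C$. Let $W$ be the component of the interior of $H(0)$ containing $0$. By Lemma \ref{lem:conformal}, the maps $h_\gamma$, $\gamma\in\Gamma$, are automorphisms of the bounded domain $W$ fixing $0$. They lift to rotations of the universal covering disc. So there is a local coordinate $t$ at $0$ in which they are all rotations.

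Let $\chi(\cdot,t)$ be the leaf through the point of coordinate $t$. The function $\chi$ is holomorphic and injective in $t$ by Lemma \ref{lem:conformal}, and all its $x$-derivatives are bounded by Lemma \ref{lem:est}. It is therefore smooth, and $(x,t)$ are smooth coordinates near $\{y=0\}$. The function $t$ is holomorphic on the discs $\{x=\text{const}\}$ and constant on the leaves, which are transverse complex curves. Hence $t$ is holomorphic. Its monodromy is unitary, so $(U,C)$ is vertically linearizable.

Conversely, let $t$ be a holomorphic equation of $C$ with unitary monodromy, and let $r$ be small. On each leaf of $\HH_r$, the function $t$ is bounded and holomorphic, hence constant. These constants form a non trivial continuum which contains $0$ and is invariant under a dense group of rotations. This continuum is a disc, so $H_r$ is a neighborhood of $C$. \qed

\section{Materialization of resonances}\label{S:material}

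\subsection{Norms and changes of variable}

Let $\mathcal A_r$ be the Banach algebra of series
$$g=\sum_{k\ge0,\ \nu\in\Gamma^*}g_{k,\nu}\,e_\nu(x)y^k\quad\text{with}\quad\|g\|_r=\sum|g_{k,\nu}|r^k<\infty.$$
If $g=O(y^K)$ and $\rho\le r$, then $\|g\|_\rho\le(\rho/r)^K\|g\|_r$. Put $g^\psi=g(x,ye^{\psi})$. If $\|\psi\|_\rho$ and $\|\psi'\|_\rho$ are at most $1/K$, then
\begin{equation}\label{eq:comp}
\|g^\psi\|_\rho\le\|g\|_{\rho e^{1/K}},\qquad\|g^\psi-g^{\psi'}\|_\rho\le K\|g\|_{\rho e^{2/K}}\|\psi-\psi'\|_\rho.
\end{equation}
The second inequality uses $ke^{k/K}\le Ke^{2k/K}$.

Let $\Theta=y\partial_y$, $\Db_\kappa=\db+\kappa\Theta$ and $D_\kappa=\partial-\bar\kappa\Theta$. The last two operators are the derivatives along the graphs $y=te_\kappa(x)$. They multiply $e_\nu y^k$ by $\nu+k\kappa$ and $-\overline{(\nu+k\kappa)}$ respectively, so
\begin{equation}\label{eq:iso}
\|D_\kappa g\|_r=\|\Db_\kappa g\|_r.
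\end{equation}

For $y=e_\lambda e^\ell$, equation \eqref{eq:E} becomes
\begin{equation}\label{eq:log}
\db\ell+\mu(x,y)\,\partial\ell=f(x,y),
\end{equation}
with $f=F/y+\bar\lambda\mu=O(y)$. More generally, call {\bf system of order $K$ and radius $r$} a pair $(\mu,f)$ with
$$\|\mu\|_r\le\tfrac14,\qquad\|f\|_r\le1,\qquad f=O(y^K).$$
Its solutions are the $C^1$ functions $y=e_\lambda e^\ell$ on $\C$ which satisfy $|y|\le r$ and \eqref{eq:log}. Our equation is a system of order $1$ for every small $r$.

Let $\varphi$ be polynomial in $y$, with $\Db_\lambda\varphi\in\mathcal A_r$. By the chain rule, substituting $ye^{\varphi(x,y)}$ for $y$ changes $(\mu,f)$ into
\begin{equation}\label{eq:change}
\mu^+=\mu^\varphi,\qquad f^+=\frac{f^\varphi-\Db_\lambda\varphi-\mu^\varphi D_\lambda\varphi}{1+\Theta\varphi}.
\end{equation}

\subsection{The homological equation in the absence of compact curves}

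The obvious bound for the solution below involves $1/\omega(2K)$. When there is no periodic solution, only its logarithm is needed.

\begin{prop}\label{prop:key}
Let $(\mu,f)$ be a system of order $K$ and radius $r$ with no periodic solution. Set
$$\beta=\frac1{40K^2},\qquad\rho=r\beta^{1/K},\qquad L=\log\Big(e+\frac{2K}{\omega(2K)}\Big).$$
Then there is $\varphi=\sum_{K\le k<2K}\varphi_k(x)y^k$ such that
$$\Db_\lambda\varphi+\mu D_\lambda\varphi\equiv f\mod y^{2K},\qquad\|\Db_\lambda\varphi\|_\rho\le2\beta,\qquad\|\varphi\|_\rho\le5KL.$$
\end{prop}

\begin{proof}
We write $\omega=\omega(2K)$ and $\|\cdot\|=\|\cdot\|_\rho$. We denote by $[g]$ the part of $g$ of degree $K\le k<2K$ in $y$.

{\it The linear equation.} For $\varphi=[\varphi]$, let $\Lambda\varphi=[\Db_\lambda\varphi+\mu D_\lambda\varphi]$. Take $\Db_\lambda\varphi$ as the unknown, and use \eqref{eq:iso} and $\|\mu\|\le\frac14$. A Neumann series shows that $\Lambda\varphi=[g]$ has a unique solution for each $g\in\mathcal A_\rho$, and that
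\begin{equation}\label{eq:Lambda}
\omega\|\varphi\|\le\|\Db_\lambda\varphi\|\le\tfrac43\|\Lambda\varphi\|.
\end{equation}
Define $\varphi$ by $\Lambda\varphi=[f]$. As $\|f\|\le\beta$, it remains only to bound $\|\varphi\|$.

{\it The branch at the nearest resonance.} Choose $n\le2K$ and $\kappa\in\frac1n\Gamma^*$ with $n|\kappa-\lambda|=\omega$. Put $\delta=\kappa-\lambda$ and $\theta=-\bar\delta/\delta$. Then $\omega/(2K)\le|\delta|\le\omega$ and $|\theta|=1$. Call $e_\nu y^k$ resonant if $\nu+k\kappa=0$. For the other monomials, $|\nu+k\kappa|\ge2/n\ge1/K$.

Every $g\in\mathcal A_\rho$ with $g=O(y^K)$ can be written uniquely as
$$g=\Db_\kappa\psi+s,$$
where $s$ has only resonant terms and $\psi$ has none. We have $\|\psi\|\le K\|g\|$. The linear map $Sg=D_\kappa\psi+\theta s$ is an isometry. Consider the equation
\begin{equation}\label{eq:fixed}
g=f^\psi-\mu^\psi\,Sg
\end{equation}
on the ball $\|g\|\le4\beta$. On this ball $\|\psi\|\le1/(10K)$. Since $\rho e^{2/K}\le r$, the estimates \eqref{eq:comp} show that the right-hand side has norm at most $e\beta+\beta\le4\beta$, and Lipschitz constant at most
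$$e^2K^2\beta+K^2\beta+\tfrac14<\tfrac12.$$
So \eqref{eq:fixed} has a solution in the ball.

As $s$ is resonant, $\tilde s(t)=s(x,te_\kappa(x))$ does not depend on $x$. It is holomorphic for $|t|<\rho$, with $|\tilde s|\le1$ and $\tilde s=O(t^K)$. For $0<|t|<\rho$, the function
$$y(x)=te_\kappa(x)\exp\psi(x,te_\kappa(x))$$
is $n\Gamma$-periodic and bounded by $r$. Writing $y=e_\lambda e^\ell$ and using \eqref{eq:fixed}, we find
$$\db\ell+\mu(x,y)\,\partial\ell-f(x,y)=\big(\delta-\tilde s(t)\big)\big(1+\theta\mu(x,y)\big).$$

{\it The omitted value.} There is no periodic solution, so $\tilde s$ omits the value $\delta$. Hence $h=\log(1-\tilde s/\delta)$ is holomorphic for $|t|<\rho$, with $h(0)=0$ and $\operatorname{Re}h\le L$. By Carath\'eodory's inequality, its Taylor coefficients satisfy $|h_k|\rho^k\le2L$. Since $h\equiv-\tilde s/\delta$ modulo $t^{2K}$, and there is at most one resonant monomial in each degree,
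\begin{equation}\label{eq:cara}
\|[s]\|\le2KL|\delta|.
\end{equation}

{\it Conclusion.} Modulo $y^{2K}$, equation \eqref{eq:fixed} reads $g+\mu Sg\equiv f$. We have $\Db_\kappa=\Db_\lambda+\delta\Theta$ and $D_\kappa=D_\lambda+\theta\delta\Theta$. Therefore
$$\Lambda(\varphi-[\psi])=\big[(s+\delta\,\Theta\psi)(1+\theta\mu)\big].$$
By \eqref{eq:cara}, the right-hand side has norm at most $\frac54(2KL+\frac15)|\delta|\le3KL\omega$. Then \eqref{eq:Lambda} gives $\|\varphi-[\psi]\|\le4KL$, whence $\|\varphi\|\le5KL$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:material}: the alternative}

The two cases exclude each other. Indeed, let $t$ be an equation of $C$ with unitary monodromy. By the maximum principle, $t$ is locally constant on any compact curve close to $C$. But the non zero levels of $t$ cover $C$ with infinitely many sheets, because $N_C$ is not torsion.

Assume now that some neighborhood of $C$ contains no elliptic curve disjoint from $C$. For small $r_0$, equation \eqref{eq:log} is then a system of order $1$ and radius $r_0$ with no periodic solution.

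Consider any system of order $K$ and radius $r$ with no periodic solution. Let $\varphi$ be given by Proposition \ref{prop:key}, and set
$$r^+=\rho\,(100K^3L)^{-1/K}=r\,(4000K^5L)^{-1/K}.$$
Then $\|\varphi\|_{r^+}\le1/(20K^2)$, and
\begin{equation}\label{eq:small}
\|\varphi\|_{r^+},\ \|\Theta\varphi\|_{r^+},\ \|\Db_\lambda\varphi\|_{r^+}\ \le\ \frac1{10K}.
\end{equation}
By \eqref{eq:comp}, the pair \eqref{eq:change} satisfies $\|\mu^+\|_{r^+}\le\frac14$ and $\|f^+\|_{r^+}\le\frac{10}9(e+\frac52)\beta\le1$. Moreover $f^+=O(y^{2K})$. So it is a system of order $2K$ and radius $r^+$. It has no periodic solution, since a periodic solution $y$ would give the periodic solution $ye^{\varphi(x,y)}$ of the previous system.

We iterate with $K=2^j$, obtaining radii $r_j$ and functions $\varphi_j$. We have $L\le2K\log(e+1/\omega(2K))$. Thus condition \eqref{eq:P} implies that $\sum_j\log(r_j/r_{j+1})$ converges, and $r_\infty=\lim r_j>0$.

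The first $j$ substitutions compose to $y\mapsto ye^{\Phi_j}$, where $\Phi_0=0$ and $\Phi_{j+1}=\varphi_j+\Phi_j^{\varphi_j}$. The chain rule gives
\begin{align*}
1+\Theta\Phi_{j+1}&=(1+\Theta\Phi_j)^{\varphi_j}\,(1+\Theta\varphi_j),\\
\Db_\lambda\Phi_{j+1}&=(\Db_\lambda\Phi_j)^{\varphi_j}+(1+\Theta\Phi_j)^{\varphi_j}\,\Db_\lambda\varphi_j.
\end{align*}
By \eqref{eq:comp} and \eqref{eq:small}, the norms of $\Phi_j$, $\Theta\Phi_j$ and $\Db_\lambda\Phi_j$ in $\mathcal A_{r_j}$ are bounded. Each coefficient of $\Phi_j$ is eventually constant. So the formal limit $\Phi=O(y)$ belongs to $\mathcal A_{r_\infty}$, as do $\Theta\Phi$, $\Db_\lambda\Phi$ and $D_\lambda\Phi$. By \eqref{eq:change}, it satisfies
$$\Db_\lambda\Phi+\mu^\Phi D_\lambda\Phi=f^\Phi$$
for the original pair $(\mu,f)$.

Consequently $y=te_\lambda\exp\Phi(x,te_\lambda)$ is a leaf for each $|t|<r_\infty$. Near $\{y=0\}$, this relation defines a $C^1$ function $t(x,y)$. It is holomorphic in $y$ and constant on leaves, hence holomorphic. It is a reduced equation of $C$, and $t(x+\gamma,y)=t(x,y)/e_\lambda(\gamma)$. Thus $(U,C)$ is vertically linearizable. \qed

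\subsection{Proof of Theorem \ref{THM:material}: sharpness}

Here we write $C=\C/(\Z+\tau\Z)$ with $\operatorname{Im}\tau>0$, the monodromy along $(1,\tau)$ being $(1,e^{2i\pi\alpha})$. For $q_n\le K<q_{n+1}$, the number $\omega(K)$ is comparable to $1/q_{n+1}$. So if \eqref{eq:P} fails, then $\sum q_n^{-1}\log\log q_{n+1}=\infty$. By \cite{PM93}, there is a non linearizable germ $f(y)=e^{2i\pi\alpha}y+\cdots$ with no periodic orbit near $0$ other than $0$.

Let $U$ be its suspension, obtained from a neighborhood of the strip $\{0\le\operatorname{Im}x\le\operatorname{Im}\tau,\ y=0\}$ in $\C^2$ by the identifications
$$(x,y)\sim(x+1,y)\sim(x+\tau,f(y)).$$
By uniqueness, $\F_0$ is the foliation $dy=0$. Its holonomy is not linearizable, so $(U,C)$ is not vertically linearizable. It remains to show that an elliptic curve $C'$ close to $C$, and disjoint from it, would give a small non zero periodic orbit of $f$.

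The projection $x:C'\to C$ is non constant, hence an unramified covering. So $C'$ contains graphs of holomorphic functions $y_j$ on the strip, indexed by $j\in\Z/n\Z$, which are periodic under $x\mapsto x+n$ and satisfy $y_j(x+\tau)=f(y_{j+1}(x))$ for real $x$. If they are constant, we have the required orbit. Otherwise none of them is constant.

Real translations in $x$ are automorphisms of $U$. Since $C'\cdot C'=0$, each of them sends $C'$ to itself or to a disjoint curve. Hence, if $y_j(x+s)=y_j(x)$ at one point for a real $s$, then $s$ is a period of $y_j$. Modulo the common minimal real period, each $y_j$ thus maps horizontal circles to Jordan curves. By continuity, and because $f$ preserves orientation, these curves all have the same orientation.

By the argument principle, $y_j$ is univalent on the open cylinder. So of the two Jordan domains $W_j$ and $W_j'$ bounded by the images of the lower and upper boundary circles, one is relatively compact in the other. The order is determined by the orientation, and is the same for all $j$. As $f(W_{j+1})=W_j'$, either $f^n$ or $f^{-n}$ maps $W_0$ into a compact subset of itself. By the Schwarz lemma, $f$ has a small attracting or repelling periodic orbit. It is not the indifferent point $0$, and we have a contradiction. \qed

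\end{document}
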